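\documentclass[12pt]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=1in]{geometry}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Amenability and non-amenability of gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact Lie group with non-abelian identity component. We show that the group of maps from a compact manifold $X$ to $K$ of class $C^k$, $1\le k\le\infty$, or of Sobolev class $H^s$, $s>\frac12\dim X$, is amenable if and only if $\dim X\le2$. The group of continuous maps is amenable in every dimension. The same holds for gauge groups of principal bundles. This answers a question of Carey and Grundling. The cases known before were one-dimensional, of class $C^0$ (Malliavin and Malliavin 1992) and $H^1$ (Pestov 2023).
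\end{abstract}

\maketitle

\section{Introduction}

A topological group is \emph{amenable} if each of its continuous actions on a non-empty compact space preserves a regular Borel probability measure. Equivalently, the bounded right uniformly continuous functions on the group carry a left-invariant mean. If the bounded left uniformly continuous functions carry such a mean, the group is \emph{skew-amenable}.

Motivated by the search for gauge-invariant states, Carey and Grundling \cite{CG} asked whether the groups of $C^\infty$, $C^k$ or Sobolev maps from a compact manifold to $SU(n)$ are amenable in their natural topologies. For continuous paths and loops a positive answer follows from the work of Malliavin and Malliavin \cite{MM}, as explained in \cite{P20}. Pestov proved that the groups of $H^1$ paths and loops are skew-amenable \cite{P20} and amenable \cite{P23}. We know of no earlier result for higher smoothness, or for manifolds of dimension two and above.

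We answer the question in all these cases. Let $K$ be a compact Lie group and $P$ a smooth principal $K$-bundle over a compact connected smooth manifold $X$, possibly with boundary. The \emph{gauge group} of $P$ consists of the sections of the group bundle $P\times_KK$, where $K$ acts on itself by conjugation. For the trivial bundle these are the maps $X\to K$.

\begin{theorem}\label{th:main}
Suppose the identity component of $K$ is non-abelian. Let $\G$ be the gauge group of $P$ of class $C^k$, $1\le k\le\infty$, or of class $H^s$, $s>\frac12\dim X$, with the corresponding topology.
\begin{enumerate}
\item If $\dim X\le2$, then $\G$ is amenable. So is the subgroup of its elements that are trivial at a given point.
\item If $\dim X\ge3$, then $\G$ is neither amenable nor skew-amenable.
\end{enumerate}
\end{theorem}

If the identity component of $K$ is abelian, then $\G$ is virtually abelian, hence amenable. The main theorem of \cite{P23} is the case $\dim X=s=1$. For the uniform topology the answer is different.

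\begin{theorem}\label{th:cont}
For every compact Lie group $K$ and in every dimension, the continuous gauge group of $P$ is amenable in the uniform topology. So is $C(Y,K)$ for every compact Hausdorff space $Y$.
\end{theorem}

In particular, the unitary group of $C(Y,M_n(\mathbb C))$ is amenable in norm. Alekseev, Schmidt and Thom \cite{AST} proved norm amenability of the unitary groups of one-dimensional noncommutative CW-complexes, and singled out $Y=[0,1]^2$ as the next open case.

Section \ref{s:prelim} fixes the notation, and Theorem \ref{th:cont} is proved in Section \ref{s:cont}. In Section \ref{s:conn} we construct asymptotically invariant random connections on surfaces, from which Theorem \ref{th:main}(1) is deduced in Section \ref{s:low}. Section \ref{s:field} contains the main construction, that of a bounded field of positive divergence on the space of connections over a three-dimensional cube. It yields Theorem \ref{th:main}(2) in Section \ref{s:high}.

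\section{Preliminaries}\label{s:prelim}

We realize $K$ as a group of orthogonal matrices. Its Lie algebra splits as $\mathfrak k=\mathfrak z\oplus\g$, where $\mathfrak z$ is the centre and $\g=[\mathfrak k,\mathfrak k]$. In a trivialization a connection is $d-a$, with $a$ a $\mathfrak k$-valued $1$-form, and the gauge group acts by
\begin{equation}\label{eq:action}
u\cdot a=\Ad_ua+du\,u^{-1}.
\end{equation}
This action is affine and preserves the pointwise distance between connections.

Compact groups and abelian groups are amenable. Amenability passes to extensions, to directed unions, and to the target of a continuous homomorphism with dense image (\cite{GdlH}, Prop.~4.1). We will use the following easy criterion; compare \cite{ST}.

\begin{lemma}\label{l:crit}
Let $H_0$ generate a dense subgroup of a Polish group $G$. Suppose that for each finite $H\subseteq H_0$, each neighbourhood $U$ of the identity and each $\e>0$ there is a Borel probability measure $\mu$ on $G$ with the following property. For every $h\in H$ there are random elements $u,u'$, both of law $\mu$, such that $huu'^{-1}\in U$ with probability at least $1-\e$. Then $G$ is amenable.
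\end{lemma}

\begin{proof}
A weak$^*$ cluster point of these measures is an $H_0$-invariant mean on the bounded right uniformly continuous functions. The stabilizer of such a mean is a closed subgroup.
\end{proof}

The letters $C,c$ denote positive constants that may change from line to line, and $\fint$ denotes the mean value.

\section{Amenability of groups of continuous maps}\label{s:cont}

Let $G$ be the closed subgroup of the continuous gauge group generated by the elements $e^\theta$, where $\theta$ is a smooth section of $P\times_K\g$. The uniform metric on $G$ is bi-invariant. Denote by $\mathsf W$ the associated mass transportation distance.

\begin{lemma}\label{l:cont}
There are probability measures $\mu_n$ on $G$ such that $\mathsf W(e^\theta\mu_n,\mu_n)\to0$ for every such $\theta$.
\end{lemma}

\begin{proof}
Put $r=n^{-2}$. Choose a bounded number of families of balls of radius $2r$, disjoint within each family, so that the concentric balls of radius $r$ cover $X$. For large $n$ each ball $D$ lies in one of finitely many fixed trivializing charts. Let $\phi_D$ be a smooth function supported in $D$, equal to $1$ on the smaller ball, with gradient at most $C/r$. Let the $\xi_D$ be independent and uniform in the unit ball of $\g$. Define $w$ as the product of all the $\exp(\phi_D\xi_D)$, taken family by family. It has two properties.

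First, for $\abs t\le1$ the element $e^{t\theta}we^{-t\theta}$ is within $Cr$ of an element with the same law as $w$. To obtain the latter, conjugate each $\xi_D$ by the value of $e^{t\theta}$ at the centre of $D$.

Second, the operator $\mathbb E\Ad_{w(x)}$ on $\g$ has norm at most $1-c$ for all $x$. Indeed, it is a product of contractions, one of which is conjugate to $\mathbb E\Ad_{\exp\xi_D}$. This last operator has norm less than $1$ by strict convexity, since $\g$ has no centre.

Let $w_1,\dots,w_n$ be independent copies of $w$, put $g_j=w_1\cdots w_j$, and let $\mu_n$ be the law of $g_n$. Consider $\Theta=\frac1n\sum_j\Ad_{g_j}\theta$. By the second property, the expectation of $\Theta(x)$ and its martingale differences with respect to $w_1,\dots,w_n$ are bounded by $C/n$. For fixed $\e$, Azuma's inequality gives $\mathbb P(\abs{\Theta(x)}>\e)\le Ce^{-c\e^2n}$. The section $\Theta$ is bounded and has Lipschitz constant at most $Cn^3$. A union bound over a net of polynomial size therefore shows that $\mathbb E\norm\Theta_\infty\to0$.

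Fix an integer $T\ge1$ and put $h=e^{\theta/(Tn)}$. Then
\[
e^{\theta/T}g_n=\prod_{j=1}^n\bigl(h^{n-j+1}w_jh^{-(n-j+1)}\bigr)h .
\]
By the first property, this is within $Cnr$ of an element distributed as
\[
w_1h\,w_2h\cdots w_nh=\Bigl(\prod_{j=1}^ng_jhg_j^{-1}\Bigr)g_n=\bigl(1+\Theta/T+O(T^{-2})\bigr)g_n .
\]
Hence $\mathsf W(e^\theta\mu_n,\mu_n)\le T\,\mathsf W(e^{\theta/T}\mu_n,\mu_n)\le C(T/n+\mathbb E\norm\Theta_\infty+1/T)$. Let $n\to\infty$ and then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cont}]
The group $G$ is amenable by Lemmas \ref{l:crit} and \ref{l:cont}. The exponentials of continuous sections of $P\times_K\mathfrak z$ form an abelian group $Z$ commuting with $G$. The product $ZG$ is the identity component of the gauge group, and it is open and amenable.

The group of components is virtually solvable, by a classical argument \cite{Wh}. Triangulate $X$, and let $\Gamma_j$ consist of the classes of sections that are trivial on the $j$-skeleton. Then $\Gamma_0$ has finite index, and for $j\ge1$ the group $\Gamma_{j-1}/\Gamma_j$ is a subquotient of a power of the abelian group $\pi_j(K)$. This proves the first claim.

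A finite set $H\subseteq C(Y,K)$ defines a map from $Y$ to the compact manifold $K^H$, and so a continuous homomorphism $C(K^H,K)\to C(Y,K)$. The images are amenable and form a directed family with union $C(Y,K)$.
\end{proof}

\section{The construction of asymptotically invariant connections}\label{s:conn}

Fix an integer $q\ge2$. Identify connections with $1$-forms by means of a reference connection, and put
\[
\norm a_r=\sum_{i=0}^qr^{i+1}\norm{\nabla^ia}_\infty .
\]

\begin{lemma}\label{l:conn}
Let $\dim X\le2$, let $H$ be a finite set of smooth gauge transformations, and let $\e>0$. There is $C$ such that for arbitrarily small $r>0$ there is a probability measure on the smooth connections with the following property. For each $h\in H$ there are random connections $a,a'$, both with this law, such that with probability at least $1-\e$
\[
\norm a_r,\ \norm{a'}_r\le C,\qquad\norm{h\cdot a-a'}_r\le Cr^q .
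\]
\end{lemma}

We start on the torus $\T^2$ with a rough connection, which will then be smoothed in an almost equivariant way. For a distribution $f$ put
\[
\langle f\rangle_r=r\inf\{\norm{f_1}_\infty+\norm{f_2}_\infty:\ f=f_1+r^2\Delta f_2\}.
\]

\begin{lemma}\label{l:gauss}
Given a finite set $H\subseteq C^\infty(\T^2,K)$ and $\e>0$, there is a random distributional connection $A$ such that $\langle A\rangle_r\to0$ almost surely as $r\to0$, and the laws of $h\cdot A$ and $A$ are $\e$-close in total variation for all $h\in H$.
\end{lemma}

White noise connections are familiar from the energy representation \cite{AHKMT}. We damp white noise by a slowly varying multiplier, in the manner of Mermin--Wagner arguments.

\begin{proof}
For $p\in\mathbb Z^2$ and $0<\delta\le1$ let $\omega(p)=(\log(e+\abs p))^{1/3}$ and $\sigma(p)=\delta^{-1}e^{-\delta\omega(p)}$. Put $A=\sigma(D)\xi$, where $\xi$ is white noise with values in $\mathfrak k^2$. Then
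\[
\sigma(D)^{-1}(h\cdot A)=(\Ad_h+R)\xi+\sigma(D)^{-1}(dh\,h^{-1}),
\]
where $R$ has the matrix entries $\widehat{\Ad_h}(p')\,(\sigma(p)/\sigma(p+p')-1)$. We have $\abs{\omega(p+p')-\omega(p)}\le\log(1+\abs{p'})$. Also $\norm{\omega(\cdot+p')-\omega}_{\ell^2}\le C\abs{p'}$, because $\sum_{\abs p\ge2}\abs p^{-2}(\log\abs p)^{-4/3}$ converges in dimension two. As $h$ is smooth, $R$ has Hilbert--Schmidt norm $O(\delta)$. The shift has $L^2$ norm $O(\delta)$, and $\Ad_h$ is orthogonal.

A Gaussian measure whose mean has norm $O(\delta)$, and whose covariance is within $O(\delta)$ of the identity in Hilbert--Schmidt norm, has entropy $O(\delta^2)$ relative to white noise. (Diagonalize the covariance.) By Pinsker's inequality, the total variation distance is less than $\e$ once $\delta$ is small.

The $j$-th dyadic frequency block of $A$ is a Gaussian trigonometric polynomial with pointwise standard deviation at most $C2^je^{-cj^{1/3}}$. By Bernstein's inequality and the Borel--Cantelli lemma, its supremum is almost surely $O(j2^je^{-cj^{1/3}})=o(2^j)$. Take for $f_1$ the sum of the blocks with $2^j\le1/r$, and for $f_2$ the image of the remaining sum under $r^{-2}\Delta^{-1}$. Both are $o(1/r)$.
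\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conn}]
Consider first the trivial bundle over $\T^2$. Fix $\phi\in C_c^\infty(\R^2)$ with integral $1$ and vanishing moments of orders $1,\dots,q-1$. Let $\Pi^a(x,y)$ be the parallel transport of $a$ along the segment from $y$ to $x$, in the adjoint representation. Define
\[
T_r^af(x)=\int r^{-2}\phi\Bigl(\frac{x-y}r\Bigr)\Pi^a(x,y)f(y)\,dy,\qquad
\Phi_r(a,A)=a+(T_r^a)^2(A-a).
\]
If $a$ is smooth, so is $\Phi_r(a,A)$. Moreover $\Phi_r(h\cdot a,h\cdot A)=h\cdot\Phi_r(a,A)$.

After rescaling by $r$, the series expansion of parallel transport shows that $a\mapsto\Pi^a$ is Lipschitz from the unit ball of $C^q$ to $C^q$. In $(T^a_r)^2$, the inner factor absorbs the Laplacian and the outer factor supplies $q$ derivatives. Hence, if $\norm a_r,\norm{a'}_r\le1$,
\[
\norm{(T_r^a)^2f}_r\le C\langle f\rangle_r,\qquad
\norm{(T_r^a)^2f-(T_r^{a'})^2f}_r\le C\norm{a-a'}_r\langle f\rangle_r .
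\]
For $\lambda\ge2$, Taylor's formula gives $\norm{a-(T_r^0)^2a}_r\le C\lambda^{-q-1}\norm a_{\lambda r}$. Also $\langle a\rangle_r\le\norm a_r\le\norm a_{\lambda r}$. Write $\Phi_r(a,A)-\Phi_r(a',A)$ as
\[
\bigl(1-(T_r^0)^2\bigr)(a-a')+\bigl((T_r^0)^2-(T_r^a)^2\bigr)(a-a')+\bigl((T_r^a)^2-(T_r^{a'})^2\bigr)(A-a').
\]
If $\norm a_{\lambda r},\norm{a'}_{\lambda r}\le\beta\le1$, we obtain
\[
\norm{\Phi_r(a,A)-\Phi_r(a',A)}_r\le C\bigl(\lambda^{-q-1}+\beta+\langle A\rangle_r\bigr)\norm{a-a'}_{\lambda r},\qquad
\norm{\Phi_r(0,A)}_r\le C\langle A\rangle_r .
\]
Choose $\lambda$ large, then $\beta$ small, then $\beta'$ small. Whenever $\langle A\rangle_r\le\beta'$, the map $\Phi_r(\cdot,A)$ sends the $\beta$-ball of $\norm\cdot_{\lambda r}$ into the $\beta$-ball of $\norm\cdot_r$, with Lipschitz constant $\lambda^{-q}$.

Take $A$ from Lemma \ref{l:gauss}. Choose $r_0$ so that $\norm{h^{-1}\cdot0}_{r_0}\le\beta$ for all $h\in H$, and so that $\sup_{r\le r_0}\langle A\rangle_r\le\beta'$ with probability at least $1-\e$. Put $r_j=\lambda^{-j}r_0$, $a_0(A)=0$ and $a_j(A)=\Phi_{r_j}(a_{j-1}(A),A)$. By equivariance, the sequence $h^{-1}\cdot a_j(h\cdot A)$ obeys the same recursion as $a_j(A)$, starting from $h^{-1}\cdot0$. On the above event, therefore,
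\[
\norm{a_j(A)}_{r_j}\le\beta,\qquad\norm{h\cdot a_j(A)-a_j(h\cdot A)}_{r_j}\le Cr_j^q .
\]
Couple $A$ with a copy $A'$ so that $A'=h\cdot A$ with probability at least $1-\e$. Then $a=a_j(A)$ and $a'=a_j(A')$ are as required, with $r=r_j$ and with $2\e$ in place of $\e$.

In general, cover $X$ by the interiors of finitely many closed coordinate discs, half-discs or segments over which $P$ is trivial. Place each of them in $\T^2$, and extend the restrictions of the elements of $H$ smoothly to $\T^2$. Run the construction independently for each chart, with the same $r_j$, and glue the resulting connections by a fixed partition of unity. Gluing commutes with the affine action \eqref{eq:action}, so the estimates persist.
\end{proof}

\section{Amenability in dimensions one and two}\label{s:low}

It remains to pass from connections to gauge transformations. We do this by a random gauge fixing with exponential weights, a device borrowed from McSherry and Talwar \cite{MT}.

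\begin{proof}[Proof of Theorem \ref{th:main}(1)]
Let $\G_0$ be the group of smooth gauge transformations trivial at a point $x_0$. The smooth gauge group is an extension of a compact group by $\G_0$, and smooth elements are dense in all the other groups in question. So it is enough to treat $\G_0$.

Fix a finite $H\subseteq\G_0$, $\e>0$ and an integer $k\ge1$. Apply Lemma \ref{l:conn} with $q>2k(k+1)+10$. Below, constants do not depend on $r$. On the good event of that lemma, $a$, $a'$ and $h\cdot a$ lie in a set $\mathcal A=\{\norm\cdot_r\le C\}$ of smooth connections.

In dimension at most two, the unit ball of $C^q$ has an $\eta$-net in the $C^k$ norm with at most $\exp(C\eta^{-2/(q-k)})$ elements \cite{KT}. Hence for $\eta=r^{q/2}$ the set $\mathcal A$ has an $\eta$-net $b_1,\dots,b_n\in\mathcal A$ in the $C^k$ norm, with $\log n\le Cr^{-4}$. Define the $\G_0$-invariant functions
\[
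D_i(a)=\min\Bigl\{1,\ \inf_{u\in\G_0}\norm{u^{-1}\cdot a-b_i}_{C^k}\Bigr\}.
\]
If $a\in\mathcal A$ and $\norm{u^{-1}\cdot a-b_i}_{C^k}\le1$, the equation $du=au-u(u^{-1}\cdot a)$ gives by induction
\begin{equation}\label{eq:ubound}
\norm u_{C^j}\le Cr^{-j},\qquad j\le k+1 .
\end{equation}
It follows that $D_i$ is $Cr^{-k}$-Lipschitz on $\mathcal A$ in the $C^k$ norm. On the good event,
\begin{equation}\label{eq:Di}
\abs{D_i(a)-D_i(a')}=\abs{D_i(h\cdot a)-D_i(a')}\le Cr^{q-2k-1}=o(\eta).
\end{equation}

Given $a$, choose $i$ with probability proportional to $\exp(-D_i(a)/\eta)$. Put $\delta=\eta r^{-5}$. For $a\in\mathcal A$, the probability that $D_i(a)\ge\delta$ is at most $n\exp(1-r^{-5})$, which tends to $0$. Let $u$ be the first member of a fixed dense sequence in $\G_0$ with $\norm{u^{-1}\cdot a-b_i}_{C^k}<\delta$, or the identity if there is none. Let $\mu$ be the law of $u$, and obtain $u'$ from $a'$ in the same way. By \eqref{eq:Di}, on the good event the two indices can be coupled so as to agree with probability $1-o(1)$.

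Thus $\norm{hu\cdot b_i-u'\cdot b_i}_\infty\le C\delta$ with probability at least $1-\e-o(1)$. This says that the covariant derivative of $v=huu'^{-1}$ with respect to the connection $u'\cdot b_i$ is at most $C\delta$. Since $v(x_0)=1$, integration along paths gives $\norm{v-1}_\infty\le C\delta$. By \eqref{eq:ubound}, $\norm v_{C^{k+1}}\le Cr^{-k-1}$. Interpolating,
\[
\norm{v-1}_{C^k}\le C\delta^{1/(k+1)}r^{-k},
\]
which tends to $0$ with $r$ by the choice of $q$. Lemma \ref{l:crit} applies.
\end{proof}

\section{The construction of a bounded field of positive divergence}\label{s:field}

Assume $\g\ne0$. Give $\g$ the negative of the Killing form as inner product, and let $(\xi_a)$ be an orthonormal basis, so that
\begin{equation}\label{eq:casimir}
\sum_a\langle[\xi_a,\xi],[\xi_a,\xi']\rangle=\langle\xi,\xi'\rangle .
\end{equation}
A \emph{current} on a cube in $\R^3$ is a bounded measurable function with values in $\g^3$. Brackets with $\g$-valued functions are taken componentwise. Put $\theta_{la}(x)=x_l\xi_a$, $l=1,2,3$. For a smooth map $F$ from currents to $\g^3$ define
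\[
\dv F(B)=\sum_{l,a}\bigl\langle dF_B\bigl([\theta_{la},B]+\nabla\theta_{la}\bigr)_l,\ \xi_a\bigr\rangle .
\]

\begin{lemma}\label{l:main}
Let $p>3$. There are a cube $\Omega\subset\R^3$ and constants $C_0,c_0>0$ with the following property. For every $R$ there is a smooth map $F\colon L^\infty(\Omega,\g^3)\to\g^3$ such that, whenever $\norm B_\infty\le R$,
\[
\abs{F(B)}\le C_0,\qquad\abs{dF_B([V,B]+W)}\le C_0\bigl(\norm V_{W^{1,p}}+\norm W_p\bigr),\qquad\dv F(B)\ge c_0
\]
for all smooth $V\colon\Omega\to\g$ and all currents $W$.
\end{lemma}

Such an $F$ is an infinitesimal analogue of the bounded flows of positive divergence by which Block and Weinberger \cite{BW} detect non-amenability.

The proof occupies the rest of the section. The mean value of $B$ has constant positive divergence, but is unbounded. We will pass from small scales to large ones and damp $B$ wherever its local averages become large. The divergence so lost is restored by adding currents that are quadratic in $B$, and these are later damped and replaced in their turn.

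\subsection{Weak norms}
For a cube $Q$ of side $\ell$ write $J_Q=\fint_QJ$, and put
\[
\abs J_Q=\sup\Bigl\{\fint_Q\langle\psi,J\rangle:\ \abs{\psi_Q}^2+\ell^2\fint_Q\abs{\nabla\psi}^2+\ell^4\fint_Q\abs{\nabla^2\psi}^2\le1\Bigr\}.
\]
This is a Hilbert norm for which constant brackets $[\xi,\cdot\,]$ are skew-symmetric. Let $\norm J_{Q,j}^2$ be the mean of $\abs J_{Q'}^2$ over the $8^j$ dyadic subcubes $Q'$ of depth $j$. Then $\norm J_{Q,j}$ is non-decreasing in $j$, and
\begin{gather}
\norm J_{Q,j}^2=\abs{J_Q}^2+\norm{J-J_Q}_{Q,j}^2,\qquad\abs{J-J_Q}_Q^2\le\tfrac12\norm{J-J_Q}_{Q,1}^2,\label{eq:N1}\\
\abs J_Q\le C\,8^{-j}\sum_{Q'}\abs J_{Q'},\qquad\abs J_Q\le C\fint_Q\abs J,\qquad\abs{[A,J]}_Q\le C\sup_Q\abs A\,\abs J_Q\label{eq:N2}
\end{gather}
for affine $A$, with $C$ independent of $j$.

Indeed, average the squared test norms of $\psi$ over the eight children of $Q$. By the Poincar\'e inequality, the result is at most $\abs{\psi_Q}^2$ plus $\frac14+\pi^{-2}<\frac12$ times the derivative terms on $Q$. This gives the monotonicity and the inequality in \eqref{eq:N1}. The identity in \eqref{eq:N1} holds because constants are orthogonal to currents of mean zero. For \eqref{eq:N2}, the embedding $H^2\subset L^\infty\cap W^{1,6}$ bounds both $\sup\abs\psi$ and the test norm of $\psi$ on any subcube by $C$ times its test norm on $Q$, and multiplication by an affine function is bounded on $H^2$.

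\subsection{Quadratic currents}
On a given cube $Q$ write $J^1=J$ and $J^0=J-J_Q$. Let $N$ be a symmetric bilinear map from currents on $Q$ to currents on $Q$, and write $N(J)=N(J,J)$. We call $N$ \emph{equivariant} if $2N(J,[\xi,J])=[\xi,N(J)]$ for all $\xi\in\g$, and we set
\[
\tr N(J)=\sum_{l,a}\fint_Q\bigl\langle2N(J,[\theta_{la},J])_l,\ \xi_a\bigr\rangle .
\]

\begin{lemma}\label{l:local}
Let $Q$ have side $\ell$, let $\sigma\in\{0,1\}$, and let $h$ be a large integer. There is an equivariant $\mathsf n=\mathsf n_Q^\sigma$, with values in constant currents, such that
\[
\abs{\mathsf n(J,J')}\le C_h\,\ell\,\norm{J^\sigma}_{Q,h}\norm{J'^\sigma}_{Q,h},\qquad
\tr\mathsf n(J)\ge\ell^2\norm{J^\sigma}_{Q,1}^2-C8^{-h}\ell^2\norm{J^\sigma}_{Q,h}^2,
\]
where $C$ does not depend on $h$.
\end{lemma}

\begin{proof}
By scaling, let $\ell=1$. Call the subcubes of depth $h$ cells. We take
\[
\mathsf n(J,J')_l=\iint\kappa_l(x,y)\sum_{i=1}^3[J_i(x),J'_i(y)]\,dx\,dy,
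\]
where $\kappa\colon Q\times Q\to\R^3$ is antisymmetric and smooth on each closed product of cells. For $\sigma=0$ we also require $\int\kappa(x,y)\,dy=0$. Symmetry, equivariance and the first inequality are then automatic. By \eqref{eq:casimir},
\[
\tr\mathsf n(J)=\iint g(x,y)\langle J(x),J(y)\rangle,\qquad g(x,y)=\kappa(x,y)\cdot(y-x).
\]

We first choose $g$. Let $\Pi$ be the $L^2$-projection onto the functions that are affine on each cell. Applying $1-\Pi$ to test functions shows that $\norm{J-\Pi J}_{Q,1}\le C4^{-h}\norm J_{Q,h}$. Hence
\[
\norm{J^\sigma}_{Q,1}^2\le2\norm{\Pi J^\sigma}_{Q,1}^2+C16^{-h}\norm{J^\sigma}_{Q,h}^2 .
\]
The quadratic form $2\norm{\Pi J^\sigma}_{Q,1}^2$ has a symmetric scalar kernel $g_0$, affine in each variable on each product of cells. Since $\norm{\Pi J^\sigma}_{Q,1}\le C\norm J_{L^1}$, we have $\abs{g_0}\le C$. Let $\iota(x,y)$ be $0$ if the closed cells of $x$ and $y$ meet, and $1$ otherwise. Put
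\[
g(x,y)=\iota(x,y)\bigl(g_0(x,y)-f(x)-f(y)\bigr).
\]
For $\sigma=1$ take $f=0$. For $\sigma=0$ take $f$ affine on cells and such that $\int g\,dy=0$. As $\int g_0\,dy=0$ in this case, the equation for $f$ is
\[
f(x)\int\iota\,dy+\int\iota f(y)\,dy=-\int(1-\iota)g_0\,dy .
\]
In the supremum norm, the right side is $O(8^{-h})$, and the operator on the left is within $O(8^{-h})$ of the invertible operator $f\mapsto f+\int f$. So there is a solution $f=O(8^{-h})$.

In both cases the form with kernel $g-g_0$ is bounded by $C8^{-h}\norm J_{Q,h}^2$, because each cell meets at most $27$ cells. For $\sigma=0$ this form is unchanged when $J$ is replaced by $J^0$. So $g$ gives the required lower bound. The kernel $\kappa=g\,(y-x)/\abs{y-x}^2$ settles the case $\sigma=1$.

For $\sigma=0$ we must remove $\lambda(x)=\int\kappa\,dy$ without changing $g$. Put $H(z)=\abs z^2I-z\otimes z$ and
\[
Tv(x)=\int H(x-y)\bigl(v(x)-v(y)\bigr)\,dy .
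\]
This self-adjoint operator on $L^2(Q,\R^3)$ is multiplication by a positive definite polynomial matrix, minus a finite rank operator with polynomial range. So it is Fredholm, and every $v\in\ker T$ is smooth. From $\langle Tv,v\rangle=0$ we see that $v(x)-v(y)$ is always parallel to $x-y$. The derivative of $v$ is then everywhere scalar, so $v(x)=v_0+tx$ with $v_0\in\R^3$, $t\in\R$. By antisymmetry, $\int\lambda=0$ and $\int x\cdot\lambda=-\frac12\iint g=0$. Hence $\lambda=Tv$ for some $v$, which is smooth on each closed cell. Subtract $H(x-y)(v(x)-v(y))$ from $\kappa$. This term is antisymmetric and orthogonal to $x-y$.
\end{proof}

From now on $\Lambda=2^b$, with $b$ a large integer.

\begin{lemma}\label{l:window}
Let $Q$ have side $\Lambda\ell$ and let $\sigma\in\{0,1\}$. There is an equivariant $N^\sigma$ such that, for every $T\ge0$,
\begin{gather}
\fint_Q\abs{N^\sigma(J,J')}\le C\Lambda\ell\,\norm{J^\sigma}_{Q,2b}\norm{J'^\sigma}_{Q,2b},\label{eq:W1}\\
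\tr N^\sigma(J)-T\frac\ell\Lambda\fint_Q\abs{N^\sigma(J)}\ge\frac14\ell^2\norm{J^\sigma}_{Q,b}^2-C_T\Lambda^{-1/2}\Bigl(\frac\ell\Lambda\Bigr)^2\norm J_{Q,2b}^2 .\label{eq:W2}
\end{gather}
The constants do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Put $\omega_j=2^{-\abs{j-b}/2}$ and
\[
N^\sigma=\sum_{j=0}^{2b-h}\omega_j\sum_{Q'\text{ of depth }j}\mathsf n_{Q'}^\sigma\,1_{Q'} .
\]
For fixed $h$, \eqref{eq:W1} follows from Lemma \ref{l:local} and \eqref{eq:N1}.

Let $r_j=2^{-j}\Lambda\ell$, $a_j=r_j\norm{J^\sigma}_{Q,j}$ and $A=\sum_{j=1}^{2b}\omega_ja_j^2$. Note that $a_j\le2^{2b-j}a_{2b}$. For $\sigma=1$ put $f_j=a_j$. For $\sigma=0$ let $f_j^2$ be the mean of $r_j^2\norm{J-J_{Q'}}_{Q',1}^2$ over the cubes $Q'$ of depth $j-1$. By \eqref{eq:N1}, $a_1=f_1$ and $f_j^2\le a_j^2\le f_j^2+a_{j-1}^2/4$. Hence $A\le2\sum_{j=1}^{2b}\omega_jf_j^2$.

By Lemma \ref{l:local}, the cubes of depth $j$ contribute at least $\omega_j(4f_{j+1}^2-C2^{-h}a_{j+h}^2)$ to the trace. Summing,
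\[
\tr N^\sigma(J)\ge(1-C2^{-h/2})A-C_h\Lambda^{-1/2}a_{2b}^2 .
\]
Fix $h$ with $C2^{-h/2}\le\frac12$. Lemma \ref{l:local} also gives
\[
\frac\ell\Lambda\fint_Q\abs{N^\sigma(J)}\le C\sum_{j=1}^{2b}2^{j-2b}\omega_ja_j^2\le C2^{-i}A+C_i\Lambda^{-1/2}a_{2b}^2
\]
for every $i$, by splitting the sum at $j=2b-i$. Choose $i$ with $CT2^{-i}\le\frac14$ and use $A\ge a_b^2$.
\end{proof}

\begin{remark}
This is where the dimension matters. In dimension $d$ the factor $8^{-h}$ of Lemma \ref{l:local} becomes $2^{-dh}$, and the coefficient of $a_{j+h}^2$ becomes $C2^{(2-d)h}$. It is small only for $d>2$.
\end{remark}

\subsection{The recursion}
Fix an integer $k\ge\max\{100,6p/(p-3)\}$, which will serve as a delay. Constants $C,c$ may now depend on $\g$, $p$ and $k$, but not on $\Lambda$, $R$ or $B$. We take $\Lambda$ large in terms of $\g,p,k$. Put
\[
\ell_n=\Lambda^n,\qquad L_t=\Lambda^{k+6-t/10}\quad(0\le t\le k),\qquad L=L_k .
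\]
Thus $\Lambda^{96}\le L\le\Lambda^{k-4}$. Let $\Omega=[0,\ell_k]^3$, and call its dyadic subcubes of side $\ell_n$ the \emph{$n$-cubes}. Let $E_n$ denote averaging over $n$-cubes, and let $\abs J_n$ be the function equal to $\abs J_Q$ on each $n$-cube $Q$. For $j\le n$ we have $\abs J_n^2\le E_n\abs J_j^2$ and $\abs J_n\le CE_n\abs J_j$. \emph{Throughout, $m$ stands for $n-k$.}

Choose $n_0<0$ with $\ell_{n_0}R\le1$. We define currents $O_n,N_n$ and damping factors $0<s_n\le1$, with $s_n$ constant on $n$-cubes. Write $S_{i,n}=\prod_{i<j\le n}s_j$, an empty product being $1$.

For $n\le n_0$ put $s_n=1$, $N_n=0$ and $O_n=B$. For $n_0<n\le k$ put
\begin{gather*}
J_{n,t}=S_{n-t-1,n-1}N_{m-t}\quad(0\le t<k),\qquad J_{n,k}=S_{m,n-1}O_m,\\
e_n=\sum_{t=0}^k\frac{\ell_m^2}{L_t^2}E_n\abs{J_{n,t}}_m^2,\qquad
d_n=\sum_{t=0}^k\frac{\ell_{m-1}^2}{L_t^2}E_n\abs{J_{n,t}}_{m-1}^2,\qquad
\chi_n=\frac{\Lambda^4d_n}{1+\Lambda^4d_n},\\
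s_n=(1+e_n)^{-1/2}\ \text{ if }n\le0,\qquad s_n=1\ \text{ if }n>0,\qquad O_n=s_n(O_{n-1}+N_m),\\
N_n=\sum_{t<k}L_t^{-2}N^1(J_{n,t})+L^{-2}N^0(J_{n,k})+\chi_nL^{-2}N^1(J_{n,k}).
\end{gather*}
Here $N^0$ and $N^1$ are applied separately on each $(m+1)$-cube. So $N_n$ is created at time $n$ and joins the old current $O$ at time $n+k$, after which it is damped. With $S_n=S_{n,0}$, define
\begin{equation}\label{eq:F}
F(B)=\fint_\Omega\Bigl(O_k+\sum_{0<n\le k}N_n\Bigr)=\fint_\Omega\Bigl(S_{n_0}B+\sum_{n_0<n\le k}S_{n+k-1}N_n\Bigr).
\end{equation}
All these objects depend smoothly on $B$. The definitions give $\sum_tJ_{n,t}=O_{n-1}+N_m$ and
\begin{equation}\label{eq:shift}
J_{n+1,t+1}=s_nJ_{n,t}\quad(t<k-1),\qquad J_{n+1,k}=s_n(J_{n,k}+J_{n,k-1}).
\end{equation}

Let $\norm B_\infty\le R$. Put $\bar e_n=s_n^2e_n$, and let $e_n=\bar e_n=d_n=0$ for $n\le n_0$. Then $e_n\le\Lambda^2d_n$, and $\bar e_n=1-s_n^2$ for $n\le0$. By \eqref{eq:W1},
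\begin{equation}\label{eq:Nsize}
E_n\abs{N_n}\le C\Lambda^3d_n/\ell_m .
\end{equation}
An $n$-cube consists of $\Lambda^3$ cubes of the next level, so $\ell_{n-1}\abs{N_n}_{n-1}\le C\Lambda^{k+5}d_n$. This bounds the term $t=0$ of $d_n$, and \eqref{eq:shift} bounds the others:
\begin{equation}\label{eq:drec}
d_n\le2\Lambda^{1/5}E_n\bar e_{n-1}+C\Lambda^{-2}E_nd_m^2+1_{\{n=n_0+1\}} .
\end{equation}
By induction, $d_n\le4\Lambda^{1/5}$ for $n\le0$. For $0<n\le k$ it follows that $d_n$ is bounded in terms of $\Lambda$. Since $O_k=\sum_tJ_{k,t}$, this proves the bound on $\abs{F(B)}$ in Lemma \ref{l:main}.

\subsection{Sums over scales}
Fix $V$ and $W$. A dot will denote the derivative at $B$ in the direction $[V,B]+W$. Let $\varphi\ge\max\{\abs{\nabla V},\abs W\}$ be bounded and bounded away from zero, and put $w_n=(E_n\varphi^p)^{1/p}$. We speak of the \emph{affine case} when $V=\theta_{la}$, $W=\nabla\theta_{la}$ and $\varphi=1$.

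To treat this case together with the general one, let $\nu$ denote any quantity that is zero in the affine case and is in general bounded in terms of $\g,p,k,\Lambda$. Put $\vartheta=\Lambda^{-1}$ in the affine case and $\vartheta=\Lambda^{3/p-1}$ in general. Then $\vartheta^k\le\Lambda^{-6}$, and
\begin{equation}\label{eq:w}
\ell_jw_j\le\vartheta^{n-j}\ell_nw_n\quad(j\le n),\qquad E_n\sup_{j\le n}w_j^2\le Cw_n^2 .
\end{equation}
The second inequality follows from the weak type $(1,1)$ of the dyadic maximal function, since $p>2$.

Consider families $y=(y_n)_{n_0<n\le0}$ of non-negative functions, with $y_n$ constant on $n$-cubes. For $q=0,1,2$ let $[y]_q$ be the least number such that
\[
\sum_{n_0<n\le r}E_r(S_{n,r}y_n)\le[y]_q\,w_r^q\qquad\text{for all }r\le0 .
\]

\begin{lemma}\label{l:sums}
The following hold.
\begin{enumerate}
\item[(a)] $y_n\le[y]_qw_n^q$ and $[1-s]_0\le1$. For $q=0,1$, $[\sqrt{yy'}]_q^2\le[y]_0[y']_{2q}$.
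\item[(b)] $[wy]_{q+1}\le C[y]_q$ for $q=0,1$. In particular, $[y^2]_2\le C[y]_1^2$.
\item[(c)] If $0\le j\le2k$, then $\sum_{n\le r}E_r(S_{n+j,r}y_n)\le C[y]_qw_r^q$. In particular, the delayed family $y'_n=E_ny_{n-j}$ satisfies $[y']_q\le C[y]_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use the term $n=r$, the identity $\sum_nS_{n,r}(1-s_n)=1-S_{n_0,r}$, and the Cauchy--Schwarz inequality.

For (b), let $w_j^*=\max_{j\le i\le r}w_i$ and $w_{r+1}^*=0$. Then $w_n\le\sum_{j=n}^r(w_j^*-w_{j+1}^*)$, and the $j$-th summand is non-negative and constant on $j$-cubes. Hence
\[
\sum_nE_r(S_{n,r}w_ny_n)\le\sum_jE_r\Bigl((w_j^*-w_{j+1}^*)\sum_{n\le j}E_j(S_{n,j}y_n)\Bigr)\le[y]_q\,E_r\sup_{j\le r}w_j^{q+1},
\]
and \eqref{eq:w} applies.

For (c), we have $\sum_n(S_{n+j,r}-S_{n,r})\le j$. So the sum exceeds the undelayed one by at most $j[y]_qE_r\sup_nw_n^q$.
\end{proof}

We use this lemma freely below. Together with \eqref{eq:drec} and the bound $d_m\le4\Lambda^{1/5}$, it gives
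\begin{equation}\label{eq:dsum}
[\bar e]_0\le2,\qquad[d]_0\le C\Lambda^{1/5}.
\end{equation}

Let $A_n$ be the $L^2$-projection of $V$ onto the functions that are affine on $n$-cubes. By Morrey's inequality, $\abs{V-A_n}\le C\ell_nw_n$ and $\abs{\nabla A_n}\le Cw_n$. Let $\beta_n$ equal $\ell_n^{-1}\sup_Q\abs{A_n-A_{n-1}}$ on each $n$-cube $Q$. The $L^2$ case of Dorronsoro's theorem \cite{D}, applied to an extension of $V$ from an $r$-cube, states that
\[
\sum_{n\le r}\ell_n^{-2}E_r\abs{V-A_n}^2\le CE_r\abs{\nabla V}^2 .
\]
In the affine case $A_n=V$. Hence $[\beta^2]_2\le\nu$.

\subsection{The derivative}
Put
\[
z_n=\dot s_n/s_n,\qquad\alpha_n=\dot N_n-[V,N_n],\qquad\rho_n=E_n\abs{\alpha_n}.
\]
Let $v\ge1$ be the least number such that $\abs{z_n}\le v\ell_mw_n\sqrt{\bar e_n}$ for all $n\le0$. It is finite because $\dot e_n=0$ wherever $e_n=0$. By \eqref{eq:w},
\begin{equation}\label{eq:z}
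\abs{z_m}\le v\vartheta^k\ell_mw_n\sqrt{\bar e_m},\qquad\sum_{j<n}\abs{z_j}\le2v\vartheta\ell_mw_n .
\end{equation}
Our aim is to bound the finite number
\[
M_0=v+[\rho]_1+v\Lambda^2\vartheta^kL .
\]
We write $M$ for any quantity of the form $CM_0+\nu$.

\smallskip\noindent\emph{Step 1: the old current.} For $n\le0$ define
\[
Y_n=\dot O_n-[A_n,O_n]-\sum_{m<j\le n}S_{j,n}z_jO_j .
\]
Differentiating the recursion for $O_n$ gives $Y_n=s_n(Y_{n-1}+U_n)$, where
\[
U_n=\alpha_m+z_mJ_{n,k}+[V-A_{n-1},N_m]+[A_{n-1}-A_n,O_{n-1}+N_m].
\]
Let $y_n=E_n\abs{U_n}_{n-1}$. By \eqref{eq:N2}, \eqref{eq:Nsize} and \eqref{eq:z}, for $n>n_0$,
\[
y_n\le CE_n\rho_m+Cv\vartheta^kL\,w_n\sqrt{e_nE_n\bar e_m}+\nu\bigl(w_nE_nd_m+\beta_n\sqrt{d_n}\bigr).
\]
Hence $[y]_1\le M$, by \eqref{eq:dsum} and $e_n\le\Lambda^2d_n$. For $n\le n_0$ we have $Y_n=W+[V-A_n,B]$, so $E_n\abs{Y_n}\le Cw_n$. For $n>n_0$ we have $Y_n=S_{n_0,n}Y_{n_0}+\sum_{n_0<j\le n}S_{j-1,n}U_j$. Therefore, by \eqref{eq:N2},
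\begin{equation}\label{eq:Y}
\abs{Y_n}_n\le Mw_n\qquad(n\le0).
\end{equation}
For $n>n_0$, the quantity $\delta_n=E_n\abs{Y_n-Y_{n-1}}_{n-1}$ is at most $M(1-s_n)w_n+y_n$. So $[\delta]_1\le M$.

We also need the oscillation
\[
o_n^2=E_n\abs{Y_{n-2}-E_nY_{n-2}}_{n-2}^2 .
\]
By \eqref{eq:Y}, $o_n\le Mw_n$ for $n\le1$. By \eqref{eq:N1} and \eqref{eq:Y}, for $n\le0$,
\[
o_n^2\le2\bigl(E_n\abs{Y_{n-2}}_{n-2}^2-\abs{Y_{n-2}}_n^2\bigr)
\le2E_n\bigl(\abs{Y_{n-2}}_{n-2}^2-\abs{Y_n}_n^2\bigr)+Mw_n(\delta_n+E_n\delta_{n-1}).
\]
Since $S_{n,r}\le1$ increases with $n$, summation by parts gives pointwise
\[
\sum_{n_0<n\le r}S_{n,r}\bigl(\abs{Y_{n-2}}_{n-2}^2-\abs{Y_n}_n^2\bigr)\le4\sup_{n\le r}\abs{Y_n}_n^2 .
\]
With \eqref{eq:Y} and \eqref{eq:w}, this yields
\begin{equation}\label{eq:osc}
[o^2]_2\le M^2 .
\end{equation}
Here and below, delays bring in at most $2k$ terms $\delta_j$ or $o_j$ with $j\le n_0$. Each is at most $Cw_j$, so they only change the constants.

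\smallskip\noindent\emph{Step 2: the currents $J_{n,t}$.} For $n_0<n\le k$ we have
\begin{equation}\label{eq:Jdot}
\dot J_{n,t}=[A_{m+1},J_{n,t}]+\zeta_{n,t}J_{n,t}+1_{\{t=k\}}S_{m,n-1}Y_{m-1}+Z_{n,t},
\end{equation}
where $\zeta_{n,t}$ is the sum of the $z_j$ with $\max\{n-t,m+1\}\le j<n$, and
\begin{align*}
Z_{n,t}&=S_{n-t-1,n-1}\bigl(\alpha_{m-t}+[V-A_{m+1},N_{m-t}]\bigr)\qquad(t<k),\\
Z_{n,k}&=[A_m-A_{m+1},J_{n,k}]+S_{m,n-1}(Y_m-Y_{m-1})+\sum_{m<i\le n}S_{i-1,n-1}z_{i-k}J_{i,k}.
\end{align*}
Terms with $i\le n_0$ are absent. Both $\zeta_{n,t}$ and $S_{m,n-1}$ are constant on $(m+1)$-cubes, and $\abs{\zeta_{n,t}}\le2v\vartheta\ell_mw_n$.

Put $\eta_n^2=\sum_tE_n\abs{Z_{n,t}}_{m-1}^2$. By \eqref{eq:z},
\[
E_i\abs{z_{i-k}J_{i,k}}_{i-k-1}^2\le(v\Lambda\vartheta^kL)^2w_i^2d_i\le\Lambda^{-2}M^2w_i^2d_i .
\]
Estimating the other terms by \eqref{eq:N2} and \eqref{eq:Nsize}, we get
\begin{equation}\label{eq:eta}
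\eta_n^2\le C\Lambda^6E_n\Bigl(\delta_m^2+\sum_{t<k}\rho_{m-t}^2\Bigr)+\Lambda^{-2}M^2\sum_{m<i\le n}E_n(w_i^2d_i)+\nu w_n^2\sum_{i=n-2k}^nE_nd_i .
\end{equation}
Consequently $[\eta^2]_2\le\Lambda^6M^2$. In particular, $\eta_n\le\Lambda^3Mw_n$ for $n\le0$.

\smallskip\noindent\emph{Step 3: the scalar factors.} Insert \eqref{eq:Jdot} into the derivatives of $e_n$ and $d_n$. By skew-symmetry we may subtract a constant from $A_{m+1}$ on each $m$-cube, respectively on each $(m-1)$-cube. Since $w_{m+1}\le(1+\nu)w_n$, we obtain
\begin{align*}
\abs{\dot e_n}&\le(C+\nu+4v\vartheta)\ell_mw_ne_n+C\ell_mL^{-1}\sqrt{e_n}\,(Mw_n+\eta_n),\\
\abs{\dot d_n}&\le(Cv\vartheta+\nu)\ell_mw_nd_n+C\ell_{m-1}L^{-1}\sqrt{d_n}\,(Mw_n+\eta_n).
\end{align*}
For $n\le0$ we have $z_n=-\dot e_n/(2+2e_n)$, and both $e_n/(1+e_n)$ and $\sqrt{e_n}/(1+e_n)$ are at most $\sqrt{\bar e_n}$. As $\vartheta$ is small, the first inequality implies
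\begin{equation}\label{eq:v}
v\le C+\nu+\Lambda^3M/L .
\end{equation}
Also $\abs{\dot\chi_n}\le\chi_n\abs{\dot d_n}/d_n$. So we can write $\dot\chi_n=\zeta_n'\chi_n+\chi_n'$, with $\zeta'_n$ and $\chi'_n$ constant on $n$-cubes and
\[
\abs{\zeta_n'}\le(Cv\vartheta+\nu)\ell_mw_n,\qquad\abs{\chi_n'}\le C\chi_n\ell_{m-1}L^{-1}d_n^{-1/2}(Mw_n+\eta_n).
\]
Both are taken to be zero where $d_n=0$.

\smallskip\noindent\emph{Step 4: the new current.} Split $\dot N_n=N_n'+N_n''+N_n'''$. The first part comes from the terms $[A_{m+1},J_{n,t}]$ in \eqref{eq:Jdot}. The second comes from the scalars $\zeta_{n,t}$ and $\zeta_n'$. The third comes from $Y_{m-1}$, $Z_{n,t}$ and $\chi_n'$.

By equivariance, in $N_n'-[V,N_n]$ we may subtract the same constant from $A_{m+1}$ and $V$ on each $(m+1)$-cube, making both at most $C\ell_{m+1}w_{m+1}$. So \eqref{eq:W1} gives
\begin{gather}
E_n\abs{N_n'-[V,N_n]}+E_n\abs{N_n''}\le(Cv\Lambda^4+\nu)w_nd_n,\label{eq:N12}\\
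E_n\abs{N_n'''}\le C\Lambda^2L^{-1}\sqrt{d_n}\,\Bigl(\eta_n+(E_no_{m+1}^2)^{1/2}+M\chi_nw_n\Bigr).\label{eq:N3}
\end{gather}
In \eqref{eq:N3} we used that $N^0$ sees only the oscillation of $Y_{m-1}$. The mean of $Y_{m-1}$ enters only with the factor $\chi_n\le\Lambda^2\sqrt{d_n}$. By \eqref{eq:dsum}, \eqref{eq:osc} and the bound on $[\eta^2]_2$,
\begin{equation}\label{eq:rem}
\bigl[(E_n\abs{N_n'''})_n\bigr]_1\le\Lambda^6M/L,\qquad[\rho]_1\le Cv\Lambda^5+\nu+\Lambda^6M/L .
\end{equation}
Combining this with \eqref{eq:v},
\[
M_0\le C(\Lambda^5+\Lambda^2\vartheta^kL)+\nu+C(\Lambda^8/L+\Lambda^5\vartheta^k)M_0 .
\]
For large $\Lambda$ the last coefficient is at most $\frac12$. So $M_0$ is bounded independently of $R$, $B$, $V$ and $W$.

Now \eqref{eq:Jdot}, \eqref{eq:eta}, \eqref{eq:N12} and \eqref{eq:N3} bound the means of $\dot O_k=\sum_t\dot J_{k,t}$ and of $\dot N_n$, $0<n\le k$, by $w_k+\norm V_\infty$ times a constant depending on $\Lambda$. Letting $\varphi$ decrease to $\max\{\abs{\nabla V},\abs W\}$ proves the second claim of Lemma \ref{l:main}.

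In the affine case we have obtained more precisely
\begin{equation}\label{eq:affine}
\vartheta^kL\le\Lambda^{-4},\qquad M\le C\Lambda^5,\qquad v\le C,\qquad\abs{\zeta_{n,t}}+\abs{\zeta_n'}\le C\ell_{m-1}.
\end{equation}

\subsection{The divergence}
Only the affine case is needed now. Means are over $\Omega$, and sums run over $n_0<n\le k$ unless restricted further. Put
\begin{gather*}
\mathcal E_n=\ell_m^2E_n\Bigl(\sum_{t<k}L_t^{-2}\abs{J_{n,t}}_m^2+L^{-2}\abs{J_{n,k}-E_{m+1}J_{n,k}}_m^2+\chi_nL^{-2}\abs{J_{n,k}}_m^2\Bigr),\\
\Gamma=\sum_n\fint S_n\mathcal E_n,\qquad D=1+\sum_n\fint S_{n+k-1}d_n .
\end{gather*}
The terms of \eqref{eq:F} containing the factor $s_m$ add up to $S_mO_m=S_{n-1}J_{n,k}$. Hence
\[
\dot F=\fint S_{n_0}\dot B+\sum_n\fint S_{n+k-1}(N_n'+N_n''+N_n''')+\sum_n\fint S_{n-1}z_mJ_{n,k}.
\]
We estimate the contribution of each part to $\dv F$.

The first term contributes $3\dim\g\cdot\fint S_{n_0}$, since $\langle[\theta_{la},B_l],\xi_a\rangle=0$.

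For $N_n'+N_n''$, apply \eqref{eq:W2} on each $(m+1)$-cube, with $T$ a constant determined by \eqref{eq:affine}. These parts contribute at least
\[
\sum_n\fint S_{n+k-1}\bigl(\tfrac14\mathcal E_n-C\Lambda^{-1/2}d_n\bigr)\ge\tfrac14\Gamma-C\Lambda^{-1/2}D .
\]

By \eqref{eq:rem} and Lemma \ref{l:sums}(c), the parts $N_n'''$ with $n\le0$ contribute at most $C\Lambda^{11}/L$ in absolute value. For $n>0$, \eqref{eq:eta} gives $\fint\eta_n^2\le C\Lambda^{16}D$, and then \eqref{eq:N3} gives $\fint\abs{N_n'''}\le C\Lambda^{10}D/L$.

By \eqref{eq:z} and \eqref{eq:affine}, the last sum is at most
\[
C\Lambda^{-4}\sum_n\fint S_{n-1}\sqrt{e_nE_n\bar e_m}\le C\Lambda^{-2}\sum_n\fint S_{n-1}(d_n+d_m)\le C\Lambda^{-2}D
\]
in absolute value. Altogether,
\begin{equation}\label{eq:div}
\dv F\ge\fint S_{n_0}+\tfrac14\Gamma-C\Lambda^{-1/2}D .
\end{equation}

If $e_n\ge\Lambda^{-2}$, then $\chi_n\ge\frac12$ and so $\mathcal E_n\ge e_n/2$. Thus in all cases
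\begin{equation}\label{eq:dich}
e_n\le2\mathcal E_n+\min\{1,2\bar e_n\}.
\end{equation}
Bound the terms of $D$ with $n\le0$ by \eqref{eq:dsum} and Lemma \ref{l:sums}(c), and those with $n>0$ by \eqref{eq:drec} and \eqref{eq:dich}. This gives
\begin{equation}\label{eq:D}
D\le C\Lambda^{1/5}(1+\Gamma).
\end{equation}

It remains to show that $\Gamma$ makes up for the damping. By \eqref{eq:N1},
\[
e_n\le\mathcal E_n+L^{-2}\ell_m^2E_n\abs{E_{m+1}J_{n,k}}^2 .
\]
Multiply by $s_n^2$ and substitute $s_nJ_{n,k}=J_{n+1,k}-s_nJ_{n,k-1}$ from \eqref{eq:shift}. For $n\le0$ we get
\[
E_{n+1}\bar e_n\le3\Lambda^{1/5}E_{n+1}\mathcal E_n+2\Lambda^{-2}e_{n+1}.
\]
Let $\Sigma=\sum_{n\le0}\fint S_n\bar e_n$. The function $S_n$ is constant on $(n+1)$-cubes and $S_n\le S_{n+1}$. So \eqref{eq:dich} yields
\[
\Sigma\le3\Lambda^{1/5}\Gamma+2\Lambda^{-2}(2\Gamma+2\Sigma+1),\qquad\text{whence}\qquad\Sigma\le C\Lambda^{1/5}\Gamma+\tfrac12 .
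\]
On the other hand,
\[
1=\fint S_{n_0}+\sum_{n\le0}\fint S_n(1-s_n)\le\fint S_{n_0}+\Sigma .
\]
Therefore $\fint S_{n_0}+\Gamma\ge c\Lambda^{-1/5}$. By \eqref{eq:div} and \eqref{eq:D},
\[
\dv F\ge\tfrac18\Bigl(\fint S_{n_0}+\Gamma\Bigr)-C\Lambda^{-3/10}\ge c\Lambda^{-1/5}-C\Lambda^{-3/10}.
\]
For large $\Lambda$ this is a positive number independent of $R$ and $B$. Lemma \ref{l:main} is proved.\qed

\section{Non-amenability in dimensions three and higher}\label{s:high}

\begin{proof}[Proof of Theorem \ref{th:main}(2)]
Let $d=\dim X\ge3$, and take a three-dimensional coordinate cube in the interior of a trivializing chart. Restriction to the cube maps $C^k$ into every $W^{1,p}$. By the trace theorem it maps $H^s$ into $H^{s-(d-3)/2}$, and since $s-(d-3)/2>3/2$, this space embeds in $W^{1,p}$ for some $p>3$. After a dilation we thus have a continuous homomorphism $\pi\colon\G\to W^{1,p}(\Omega,K)$, with $\Omega$ as in Lemma \ref{l:main}. Its image contains $e^V$ for every smooth $V\colon\Omega\to\g$.

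The group $W^{1,p}(\Omega,K)$ acts continuously on $L^p(\Omega,\g^3)$ by \eqref{eq:action}, with $du\,u^{-1}$ projected to $\g$. For $\g$-valued $V$, the generator of the flow $e^{tV}$ is $B\mapsto[V,B]+\nabla V$. The central component of a $\mathfrak k$-valued $V$ acts trivially.

For $t=(t_{la})$ put $g_t=\exp\sum t_{la}\theta_{la}$. Then $(\partial g_t/\partial t_{la})g_t^{-1}=\theta_{la}+O(\abs t)$ in $C^1$. Let $\psi(t)$ be a smooth probability density supported sufficiently near $0$. For bounded $B$ and all large $R$, Lemma \ref{l:main} and integration by parts give
\begin{equation}\label{eq:final}
-\sum_{l,a}\int\bigl\langle F(g_t\cdot B)_l,\xi_a\bigr\rangle\,\frac{\partial\psi}{\partial t_{la}}\,dt\ge\frac{c_0}2 .
\end{equation}

Replace $F$ by its pointwise limit along an ultrafilter as $R\to\infty$. The limit is bounded and satisfies
\[
\abs{F(B)-F(B')}\le C\norm{B-B'}_p,\qquad\abs{F(e^V\cdot B)-F(B)}\le C\norm V_{W^{1,p}} .
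\]
It also satisfies \eqref{eq:final}, because the integrands are equicontinuous in $t$. By continuity, $F$ extends to $L^p$, and these properties hold for all $B,B'\in L^p$ and $V\in W^{1,p}(\Omega,\mathfrak k)$.

Put $f(u)=F(\pi(u)\cdot0)$ for $u\in\G$. This function is bounded, and it is right uniformly continuous by the second inequality. It is left uniformly continuous by the first, since
\[
\norm{\pi(uv)\cdot0-\pi(u)\cdot0}_p=\norm{\pi(v)\cdot0}_p .
\]
The functions $f_t(u)=F(g_t\pi(u)\cdot0)$ are left translates of $f$, and they depend continuously on $t$ in the supremum norm.

Suppose there were a left-invariant mean on the bounded right, or on the bounded left, uniformly continuous functions on $\G$. It would take the same value on all the $f_t$. Apply it to \eqref{eq:final} with $B=\pi(u)\cdot0$. Since each $\partial\psi/\partial t_{la}$ has integral zero, we get $0\ge c_0/2$, a contradiction.
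\end{proof}

\end{document}
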